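\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\title{The Connectivity at Infinity of Mapping Tori and a Tits Alternative for Groups of Positive Deficiency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\addvspace{12pt}\noindent{\bf Proof:}}{$\Box$\par\addvspace{12pt}}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}
\maketitle

\begin{abstract}
We prove that the mapping torus $G$ of an arbitrary endomorphism of a finitely presented group is semistable at infinity. When $G$ is not virtually cyclic, it is simply connected at infinity if and only if $H^2(G,\Z G)=0$. The same method applies to a finitely presented group of cohomological dimension two whose second $\ell^2$-Betti number vanishes: if such a group is an ascending HNN extension of a finitely generated group, then the base is free. It follows that a group of positive deficiency contains a non-abelian free subgroup unless it is $\Z$ or a solvable Baumslag--Solitar group. These exceptions are also the only non-trivial finitely presented amenable groups of cohomological dimension at most two.
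\end{abstract}

\section{Introduction}

Among contractible open manifolds of dimension at least 3, Euclidean space is the only one that is simply connected at infinity. The history of this theorem is recounted in \cite{M4}. The weaker property of semistability at infinity makes the fundamental group at infinity of a 1-ended group independent of the base ray. Whether all finitely presented groups are semistable has been a central question of the subject for over forty years; see \cite{M3}.

Ascending HNN extensions have a special place in this question. M.~Mihalik \cite{M1} proved that an ascending HNN extension of an infinite finitely presented group is semistable, and is simply connected at infinity if the base is 1-ended. The extension can be finitely presented when the base is only finitely generated, and such groups have long been considered a possible source of counterexamples (\cite{GGM}, \cite{M2}). In these groups every relation of the base becomes a consequence of the evident ones after enough conjugations by the stable letter. Mihalik \cite{M2} proved semistability when the number of conjugations needed is bounded. This is the case of \emph{bounded depth}.

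Unbounded depth arises as soon as one drops injectivity. Let $\Phi$ be an endomorphism of a finitely presented group $P$. Its \emph{mapping torus} is the finitely presented group
$$G=\langle P,t : t^{-1}pt=\Phi(p)\hbox{ for } p\in P\rangle .$$
The image of $P$ in $G$ is $Q=P/\bigcup_n\ker\Phi^n$, and $G$ is an ascending HNN extension of $Q$. If the kernels do not stabilize, then $Q$ is not finitely presented and the depth is unbounded. If $Q$ is finite, then $G$ is virtually cyclic. Our Main Theorem treats all other cases.

\begin{theorem}\label{Main}
Let $G$ be the mapping torus of an endomorphism of a finitely presented group $P$, and suppose that the image $Q$ of $P$ in $G$ is infinite. Then:

\noindent (1) $G$ is 1-ended and semistable at infinity.

\noindent (2) $G$ is simply connected at infinity if and only if $H^2(G,\Z G)=0$.

\noindent (3) If $Q$ is 1-ended, then $G$ is simply connected at infinity.
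\end{theorem}

In contrast with the criterion of \cite{M4}, no commuting elements are required. Part (2) and Poincar\'e duality give:

\begin{corollary}
If the fundamental group of a closed aspherical manifold of dimension at least 3 is the mapping torus of an endomorphism of a finitely presented group, then the manifold is covered by Euclidean space.
\end{corollary}

The principal algebraic application of the method is to groups of dimension two.

\begin{theorem}\label{Free}
Let $G$ be a finitely presented group with $\operatorname{cd}G\le2$ and $b_2^{(2)}(G)=0$. If $G$ is an ascending HNN extension of a finitely generated group $Q$, then $Q$ is free.
\end{theorem}

Write $BS(1,n)=\langle a,t:t^{-1}at=a^n\rangle$ for $n\ne0$. A group has \emph{positive deficiency} if it has a finite presentation with more generators than relators.

\begin{corollary}\label{Tits}
(1) A group of positive deficiency either contains a non-abelian free subgroup or is isomorphic to $\Z$ or to some $BS(1,n)$.

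\noindent (2) A non-trivial finitely presented amenable group of cohomological dimension at most 2 is isomorphic to $\Z$ or to some $BS(1,n)$.
\end{corollary}

For groups of deficiency one, Theorem \ref{Free} was known when $Q$ is of type $FP_2$, by work of K.~Brown and R.~Geoghegan \cite{BG}, and when $Q$ is normal, by work of D.~Kochloukova \cite{Ko}. J.~Wilson \cite{Wi} proved part (1) of the corollary for solvable groups, and \cite{Bi} and \cite{Bu} give background on the general case. D.~Degrijse \cite{De} proved that an amenable group of dimension two is solvable provided its integral group ring has no zero divisors. We make no assumption on the group ring.

Theorem \ref{Main} does not cover every finitely presented ascending HNN extension, since the group $F/S$ of \S\ref{Defs} need not be finitely presented. We do not settle semistability in that generality.

Notation is set up in \S\ref{Defs}. In \S\ref{PL} we prove a statement about arbitrary finitely generated groups, Theorem \ref{Key}, on which everything else rests. Its proof draws on three older ideas: Stallings' binding ties \cite{St1}, used in the setting of cost much as in D.~Gaboriau's work on free products \cite{Ga}; P.~Scott's complexity argument for free products \cite{Sc}; and P.~Linnell's use of von Neumann dimension to bound splittings \cite{Li}. The proof of Theorem \ref{Main} is outlined in \S\ref{Out} and carried out in \S\ref{PMT}. Theorem \ref{Free} and Corollary \ref{Tits} are proved in \S\ref{Two}.

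\section{Connectivity at Infinity and Ascending HNN Extensions}\label{Defs}

Let $X$ be a connected, locally finite CW complex. For a finite subcomplex $C$, let $X_C$ be the largest subcomplex of $X$ that misses $C$. Suppose $X$ is 1-ended and fix a proper ray. If $C\subset E$, then $\pi_1(X_E)$, based far out on the ray, maps to $\pi_1(X_C)$. We say $X$ is \emph{semistable at infinity} if for each $C$ there is a finite $D\supset C$ such that the image of this map is the same for all finite $E\supset D$. It is \emph{simply connected at infinity} if $D$ can always be chosen so that the image is trivial. A finitely presented group has one of these properties if its Cayley 2-complex does \cite{Ge}.

Let $G$ be a finitely presented ascending HNN extension of a finitely generated group $Q$, with monomorphism $\phi(q)=t^{-1}qt$. Let $F$ be free on $x_1,\dots,x_d$, and let $w\mapsto\bar w$ be an epimorphism $F\to Q$ with kernel $N$. Let $\Gamma$ be the corresponding Cayley graph of $Q$. Lift $\phi$ to $\Phi:F\to F$. For some finite $R\subset N$,
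\begin{equation}\label{pres}
G=\langle x_1,\dots,x_d,t : R,\ t^{-1}x_it=\Phi(x_i)\rangle .
\end{equation}
We write $\ncl{\cdot}$ for normal closure in $F$, and put $S=\ncl{\bigcup_{j\ge0}\Phi^j(R)}$. Then $G$ is the mapping torus of an endomorphism of $F/S$. Dividing $F/S$ by the kernels of the powers of this endomorphism makes it injective and does not change $G$. Since the base of an HNN extension embeds,
\begin{equation}\label{die}
\hbox{for each $w\in N$, \ $\Phi^n(w)\in S$ for all large $n$.}
\end{equation}
In Theorem \ref{Main} we take $P=\langle x_1,\dots,x_d:R\rangle$, and then $S=\ncl R$.

From now on $X$ is the Cayley 2-complex of (\ref{pres}). Its 2-cells are \emph{$R$-cells} and \emph{$t$-cells}. The \emph{level} of a vertex $g$ is $h(g)$, where $h:G\to\Z$ sends $t$ to 1 and $Q$ to 0. The $x_i$-edges are \emph{horizontal}. Each coset $gQ$ spans a \emph{sheet}, which is a copy of $\Gamma$ with its $R$-cells attached. A horizontal edge $e$ is the bottom of one $t$-cell $\tau(e)$, whose top is a horizontal path $e^+$ one level higher. The level of $\tau(e)$ is that of $e$.

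Replacing each edge $e$ of a horizontal path $p$ by $e^+$ gives a path $p^+$, and we say $p$ has been \emph{pushed up}. If $p$ starts at $y$ and spells $w$, then $p^+$ starts at $yt$ and spells $\Phi(w)$. A path that begins and ends at level $j$ and never rises above it can be pushed up, across $t$-cells, to a horizontal path with the same end points.

A \emph{labeling} $u$ of a graph assigns an element of some group to each directed edge. Paths may cross edges in either direction, and $u(p)$ denotes the product along $p$, with $u(e^{-1})=u(e)^{-1}$. The \emph{support} of $u$ is the set of edges with $u(e)\ne1$.

\section{Principal Lemmas}\label{PL}

Until Lemma \ref{Deep}, $Q$ is any finitely generated group, and $F$, $N$ and $\Gamma$ are as above. Fix an integer $\Delta\geq 0$ and put $m=\Delta+1$.

For a group $\Pi$ and a simplicial graph $\Theta$, the \emph{graph product} $\Pi_\Theta$ is the free product of copies of $\Pi$, one for each vertex, modulo the relations that copies at adjacent vertices commute. A set $\sigma$ of vertices generates a retract $\Pi_\sigma$. Let $\lk(v)$ be the set of neighbors of $v$ and let $\st(v)=\lk(v)\cup\{v\}$. A \emph{star subgroup} is a conjugate of some $\Pi_{\st(v)}$.

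Suppose $\Theta$ has valence at most $\Delta$, and $Q$ acts on $\Theta$ and acts freely on its vertices. Then $Q$ acts on $\Pi_\Theta$ by permuting the copies of $\Pi$. A \emph{$\Delta$-lift} is a homomorphism
$$U:F\to\Pi_\Theta\rtimes Q,$$
for any such $\Pi$ and $\Theta$, whose second coordinate is $w\mapsto\bar w$.

The first lemma uses random graphs with $Q$-invariant distribution. Suppose each member of an invariant random set is equivariantly assigned a location in $Q$. The \emph{density} of the set is the expected number of members located at 1. It does not depend on the choice of locations. This is the mass transport principle: $\sum_q f(1,q)=\sum_q f(q,1)$ for every $Q$-invariant $f:Q\times Q\to[0,\infty]$. Let $\cost(Q)\le d$ be the infimum of the edge densities of invariant random connected directed graphs with vertex set $Q$.

\begin{lemma}\label{Cost}
There is a finite set $R_\Delta\subset N$ such that, if $U$ is a $\Delta$-lift with $U(R_\Delta)=1$, then $U(F)$ meets every star subgroup trivially.
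\end{lemma}

\begin{proof}
Put $\epsilon=m^{-3}$. Choose an invariant random connected graph $\G_0$ on $Q$, without multiple edges, of edge density less than $\cost(Q)+\epsilon$. Given $r$, keep the edges $(y,yq)$ of $\G_0$ for which $q$ has length at most $r$. Add each edge of $\Gamma$ whose ends are not joined by a path of at most $r$ kept edges. The result $\G$ is connected, and the density of the added edges tends to 0 as $r\to\infty$. Fix $r$ so that $\G$ has edge density less than $\cost(Q)+\epsilon$.

Let a kept edge $(y,yq)$ spell a fixed shortest word for $q$, and let an added edge spell its generator. Let $R_\Delta$ consist of the elements of $N$ of length at most $r^2+1$, and suppose $U(R_\Delta)=1$. Then for each $w\in N$ and $y\in Q$, some loop of $\G$ at $y$ spells a word $w'$ with $U(w')=U(w)$.

Assume that $U(w)$ is a non-trivial element of a conjugate of $\Pi_{\st(v)}$. Then $w\in N$. We will rebuild $\G$ so as to lower its edge density by $\epsilon$, contradicting the definition of $\cost(Q)$. All choices are made using independent uniform random marks on vertices, so the construction is equivariant.

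\medskip\noindent\emph{Step 1: Labels.}
Let $\Omega$ be the set of $g\in Q$ whose mark exceeds that of every other $g'$ with $d_\Theta(gv,g'v)\le3$. It has density at least $\epsilon$. The stars $\st(gv)$ for $g\in\Omega$ are disjoint, and no edge joins two of them. Hence $\Pi_\Theta$ retracts onto the free product $A$ of the groups $A_g=\Pi_{\st(gv)}$, $g\in\Omega$.

If an edge of $\G$ starts at $y$ and spells $w'$, with $U(w')=(a,\bar w')$, label it by the image of $y(a)$ in $A$. The same formula then gives the label of any path. So for each $g\in\Omega$ there is a loop whose label is conjugate to a non-trivial element of $A_g$. The edges spell only finitely many words, and $Q$ acts freely on the vertices of $\Theta$. Therefore the edge labels have bounded length in the free product, and each $A_g$ occurs in boundedly many of them.

Subdivide $\G$ to obtain a graph $\G'$ in which each edge is either \emph{blank}, with label 1, or has a \emph{color} $g\in\Omega$ and a label in $A_g-\{1\}$. Insert enough blank edges that no two colored edges share a vertex. If the new vertices have density $\nu$, the edge density has gone up by $\nu$. Let $k_g$ be the number of edges of color $g$, and let $V_g$ be the set of their $2k_g$ end points.

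\medskip\noindent\emph{Step 2: Ties and shortcuts.}
We add new edges with label 1, of two kinds called \emph{ties} and \emph{shortcuts}. Each new edge belongs to some $g\in\Omega$ and joins two points of $V_g$. At any time, let $\Lambda$ be the graph formed by all vertices of $\G'$, the blank edges of $\G'$ and the shortcuts. Let $\Lambda_g$ be the graph on $V_g$ formed by the edges of color $g$ and the new edges belonging to $g$. Two points of $V_g$ are \emph{linked} if they are joined by a path of new edges belonging to $g$.

Alternate the following two operations infinitely often, each time for all $g\in\Omega$ at once.

\smallskip
\noindent (T) While two unlinked points of $V_g$ lie in one component of $\Lambda$, join such a pair by a tie.

\noindent (S) While two unlinked points of $V_g$ are joined in $\Lambda_g$ by a path with label 1, join such a pair by a shortcut.
\smallskip

\noindent Within one operation, the work done for different $g$ does not interact. In the limit we have:

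\smallskip
\noindent (a) The new edges belonging to $g$ form a forest, and linked points lie in one component of $\Lambda$.

\noindent (b) Two points of $V_g$ are linked if they lie in one component of $\Lambda$, or if they are joined in $\Lambda_g$ by a path with label 1.

\noindent (c) The graph $\Lambda_g^-$ obtained from $\Lambda_g$ by deleting the shortcuts has the same components and the same path labels as $\Lambda_g$.
\smallskip

\noindent For (c), note that each shortcut can be replaced by a path of older edges with label 1.

\medskip\noindent\emph{Step 3: No $\Lambda_g^-$ is a forest.}
Fix $g\in\Omega$. Consider loops whose label is conjugate to a non-trivial element of $A_g$, written cyclically as alternating products of paths in $\Lambda$ and \emph{segments}, which are paths in various $\Lambda_{g'}$. Choose one with the fewest segments.

By (a) and (b), a segment with label 1 could be replaced by a path in $\Lambda$. By (b), two different consecutive segments in the same $\Lambda_{g'}$ could be merged. So the labels of the segments form a cyclically reduced word in the free product $A$. Hence there is just one segment, and it lies in $\Lambda_g$. By (b) it closes up to a loop in $\Lambda_g$ with non-trivial label, and by (c) there is such a loop in $\Lambda_g^-$.

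\medskip\noindent\emph{Step 4: Counting.}
For each $g$, extend the new edges belonging to $g$ to a maximal forest of $\Lambda_g$. Let $\G''$ be $\Lambda$ together with the colored edges of these forests. By (a), $\G''$ is connected.

Suppose $\Lambda_g$ has $c_g$ components and $l_g$ ties. By (c), $\Lambda_g^-$ has first Betti number $b_g=l_g-k_g+c_g$, and $b_g\ge1$ by Step 3. The maximal forest has $2k_g-c_g$ edges. So its shortcuts and colored edges number
$$2k_g-c_g-l_g=k_g-b_g\le k_g-1 .$$
Thus the edge density of $\G''$ is at most that of $\G'$ minus $\epsilon$.

Finally, each vertex of $\G''$ outside $Q$ chooses an edge leading one step closer to $Q$. The chosen edges have density $\nu$, and they form trees that each contain exactly one point of $Q$. Collapsing these trees gives an invariant random connected graph on $Q$ of edge density less than $\cost(Q)$.
\end{proof}

The next lemma uses the Almost Stability Theorem \cite[III.8.5]{DD}: if $L$ acts on a set with finite stabilizers, and $\mathcal V$ is an $L$-invariant class of subsets under equality up to finite sets, then $\mathcal V$ is the vertex set of an $L$-tree with finite edge stabilizers.

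\begin{lemma}\label{Cube}
Let $L$ be a finitely generated subgroup of $\Pi_\Theta\rtimes Q$ that meets every star subgroup trivially. If $L$ does not split over a subgroup of order at most $m$, then $L\to Q$ is injective.
\end{lemma}

\begin{proof}
Let $Y$ be the Davis complex of $\Pi_\Theta$ \cite{Da}. Its vertices are the cosets $a\Pi_\sigma$, where $\sigma$ is a possibly empty clique, and its cubes are the intervals for inclusion. It is a CAT(0) cube complex of dimension at most $m$, on which $\Pi_\Theta\rtimes Q$ acts. A vertex stabilizer in $\Pi_\Theta$ is trivial or lies in a star subgroup. So it suffices to show that $L$ fixes a vertex.

For an edge from $a\Pi_\sigma$ to $a\Pi_{\sigma\cup\{v\}}$, the pair $(v,a\Pi_{\lk(v)})$ depends only on the dual hyperplane. An element preserving this hyperplane fixes $v$. So it lies in $\Pi_\Theta$, and hence in $a\Pi_{\lk(v)}a^{-1}$. Thus $L$ acts freely on the hyperplanes.

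For a vertex $y$, let $E_y$ be the set of halfspaces containing $y$. Any two of these sets differ by a finite set. The Almost Stability Theorem gives an $L$-tree $T$ whose vertices are the sets of halfspaces almost equal to them. If $\ell\in L$ fixes a vertex $E$ of $T$, then
$$2\,d(y,\ell y)=|E_y\bigtriangleup E_{\ell y}|\le 2\,|E_y\bigtriangleup E| ,$$
where $d$ is the edge path metric. So the stabilizer of $E$ has bounded orbits in $Y$. It therefore preserves a cube, and fixes the least vertex of that cube. Hence there is an equivariant map from the vertices of $T$ to those of $Y$. Collapse each edge of $T$ whose ends have the same image.

The stabilizer of a remaining edge fixes two vertices $y\ne y'$ of $Y$. It freely permutes the hyperplanes that are adjacent to $y$ and separate $y$ from $y'$. These hyperplanes cross pairwise, so the stabilizer has order at most $m$. By hypothesis $L$ fixes a vertex of the collapsed tree, and so it fixes a vertex of $Y$.
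\end{proof}

Fix a countable group $Q_0$ and put $M=\ell^2Q_0$. Suppose $L$ is a finitely generated group with a homomorphism to $Q_0$, so that $L$ acts on $M$ on the left. The space $Z(L)$ of 1-cocycles $L\to M$ is a Hilbert module for the right action of $Q_0$. We write $\dim$ for von Neumann dimension. It is additive, continuous under decreasing intersections, and positive on non-zero modules \cite[Chapter 1]{L2}. For $C\le Q_0$ we have $\dim M^C=1/|C|$, where $1/\infty=0$.

For a finite graph of groups decomposition $\A$ of $L$, let $Z(\A)\subset Z(L)$ be the closure of the set of cocycles that are principal on every vertex group. Put
$$c(\A)=\sum_e\frac1{|L_e|}-\sum_v\frac1{|L_v|}.$$
We call $\A$ \emph{reduced} if the group of each edge that is not a loop is proper in both adjacent vertex groups.

\begin{lemma}\label{Dim}
Suppose $\A$ is reduced, its edge groups have order at most $m$, and its vertex groups map injectively to $Q_0$. Let $K$ be the kernel of $L\to Q_0$.

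\noindent (1) $\dim Z(\A)=1+c(\A)$.

\noindent (2) If $\A$ has an edge and $V$ is an infinite vertex group, then $\dim Z(V)\le\dim Z(L)-\frac1{2m}$.

\noindent (3) If $K\ne1$, then $\xi(k)\ne0$ for some $k\in K$ and $\xi\in Z(\A)$.
\end{lemma}

\begin{proof}
Let $T$ be the Bass--Serre tree, with a base vertex $y_0$. Consider functions $\psi$ from the vertices of $T$ to $M$ whose differences along edges form an equivariant function $\eta$. Such a $\psi$ is determined by $\psi(y_0)$ and $\eta$, so these functions form a module isomorphic to $M\oplus\bigoplus_eM^{L_e}$.

The formula $\xi(\ell)=\psi(\ell y)-\ell\psi(y)$ does not depend on the vertex $y$ and defines a cocycle. The cocycles so obtained are exactly those that are principal on the vertex groups. The kernel of $\psi\mapsto\xi$ consists of the equivariant $\psi$, and is isomorphic to $\bigoplus_vM^{L_v}$. This proves (1).

For (2), let $V$ be the stabilizer of $y_0$. As $M^V=0$, the functions with $\psi(y_0)=0$ give a space of cocycles of dimension $c(\A)$, all vanishing on $V$.

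Next, every cocycle on $V$ extends to $L$. To see this, view cocycles as affine actions, and note that an affine action of a finite group has a fixed point and is determined by that point and its linear part. Proceed outward along a maximal tree of $\A$, letting each new vertex group fix a fixed point of the edge group leading to it. Then let each stable letter carry a fixed point of one of its associated subgroups to a fixed point of the other.

It follows that $\dim Z(L)\ge\dim Z(V)+c(\A)$. For each vertex $v$ other than the base vertex, the edge $e$ leading to $v$ in the maximal tree satisfies $|L_v|\ge2|L_e|$. So $c(\A)\ge\sum_e1/(2|L_e|)\ge1/(2m)$.

For (3), $K$ acts freely on $T$, so the graph $K\backslash T$ contains an embedded cycle. Lift it to a path from $y$ to $ky$ with $k\in K$, and let $e$ be an edge of this path. Let $\eta(\ell e)$ be the characteristic function of the image of $\ell L_e$ in $Q_0$, and let $\eta$ vanish on the other orbits. Then $\xi(k)$ is the signed sum of $\eta$ along the path. Its value at $1\in Q_0$ counts, with signs, the edges of the path in the orbit $Ke$. So this value is $\pm1$.
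\end{proof}

We use Linnell's accessibility theorem in the following form (\cite{Li}; see also \cite{We}). Given $d$ and $m$, there is a number $b$ such that every $d$-generator group has a reduced decomposition with at most $b$ edges, in which the edge groups have order at most $m$ and no vertex group splits over a subgroup of order at most $m$. The vertex groups are then finitely generated.

\begin{theorem}\label{Key}
Let $U_1,U_2,\dots$ be $\Delta$-lifts, possibly with different $\Pi$ and $\Theta$. Suppose that each $w\in N$ lies in $\ker U_n$ for all large $n$. Then $U_n(N)=1$ for all large $n$.
\end{theorem}

\begin{proof}
Call a finitely generated group $Q$ \emph{good} if the theorem holds for it. This does not depend on $F$. For if $F'\to Q$ is another choice, pick $\alpha:F'\to F$ and $\alpha':F\to F'$ covering the identity of $Q$. Then the $U_n\alpha$ satisfy the hypothesis for $F'$, and $U_n=U_n\alpha\alpha'$ for large $n$. Finitely presented groups, and in particular finite groups, are good.

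Suppose $Q_0$ is not good, and let $M=\ell^2Q_0$. Let $z_0$ be the infimum of $\dim Z(Q)$ over the finitely generated subgroups $Q\le Q_0$ that are not good. Choose such a $Q$ with $\dim Z(Q)<z_0+1/(2m)$. Choose lifts $U_n$ for $Q$ as in the statement, with $U_n(N)\ne1$ for every $n$, and put $L_n=U_n(F)$.

The cocycles on $F$ that vanish on all elements of $N$ of length at most $j$ form a closed submodule. It contains $Z(L_n)$ for large $n$, and these submodules decrease to $Z(Q)$ as $j\to\infty$. After discarding finitely many $n$, we may therefore assume that
$$\dim Z(L_n)<z_0+\frac1{2m}.$$
By Lemma \ref{Cost} we may also assume that $L_n$ meets every star subgroup trivially.

Let $\A_n$ be a decomposition of $L_n$ given by Linnell's theorem. By Lemma \ref{Cube} its vertex groups inject into $Q$. Since $L_n$ does not inject, $\A_n$ has an edge. By Lemma \ref{Dim}(2), each infinite vertex group $V$ has $\dim Z(V)<z_0$. Hence all vertex groups are good.

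Fix $n$. We claim that $c(\A_{n'})<c(\A_n)$ for all large $n'$. For each vertex group $V$ of $\A_n$, choose a finitely generated free group $F_V$ mapping onto $V$, with kernel $N_V$, and lift this map to $\alpha_V:F_V\to F$. The edge groups are finite, so $\ker U_n$ is the normal closure of the subgroups $\alpha_V(N_V)$ and a finite set. All of these lie in $N$. The maps $U_{n'}\alpha_V$ are $\Delta$-lifts for $V$, and $V$ is good. So for large $n'$ we have $\ker U_n\subset\ker U_{n'}$, which gives an epimorphism $L_n\to L_{n'}$ over $Q$. For large $n'$ it also kills the element $k$ that Lemma \ref{Dim}(3) provides for $\A_n$.

The vertex groups of $\A_n$ inject into $L_{n'}$ and do not split over subgroups of order at most $m$. So they are conjugate into vertex groups of $\A_{n'}$. It follows that $Z(\A_{n'})$ is contained in
$$\{\xi\in Z(\A_n):\xi(k)=0\},$$
which is a proper closed submodule of $Z(\A_n)$. Lemma \ref{Dim}(1) now proves the claim.

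Thus $c(\A_n)$ strictly decreases along a subsequence. But the number of edges and the orders of the edge groups are bounded. Along a further subsequence, the underlying graph and the orders of its edge groups are constant, and the order of each vertex group is non-decreasing. Along this subsequence $c(\A_n)$ is non-decreasing, a contradiction.
\end{proof}

We now return to the ascending HNN extension of \S\ref{Defs}.

\begin{lemma}\label{Deep}
Let $R_1\subset S$ be finite. Let $u$ be a labeling of $\Gamma$ with values in a group $\Pi$ and with finite support, which is trivial on every loop that spells an element of $R_1$. Suppose that either

\noindent (a) $S=\ncl{R_1}$, or

\noindent (b) $\Pi=\Z$ and $S=\ncl{R_1}[S,S]$.

\noindent Then for some $n$, $u$ is trivial on every loop that spells an element of $\Phi^n(N)$.
\end{lemma}

\begin{proof}
Write $u(g,w)$ for the label of the path that starts at $g$ and spells $w$. Let $\Sigma$ be the finite set of $g\in Q$ such that some path from $g^{-1}$, spelling a generator or an element of $R_1$, crosses an edge in the support of $u$. Let $\Theta$ have vertex set $Q$, with distinct $g,g'$ adjacent when $g^{-1}g'\in\Sigma^{-1}\Sigma$. Then $\Theta$ has valence at most $\Delta=|\Sigma|^2$, the group $Q$ acts on it by left multiplication, and $\Sigma$ is a clique.

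Define a $\Delta$-lift by $U(x_i)=(a_i,\bar x_i)$, where $a_i\in\Pi_\Sigma$ has coordinate $u(g^{-1},x_i)$ at $g$. For any $w\in F$, the retraction of $\Pi_\Theta$ onto the copy of $\Pi$ at $g$ sends the first coordinate of $U(w)$ to $u(g^{-1},w)$. If $w\in R_1$, then $U(w)$ lies in the direct product $\Pi_\Sigma$ and all its coordinates are trivial. So $U(R_1)=1$.

In case (a) it follows that $U(S)=1$. In case (b), $U(S)$ is a perfect subgroup of the right-angled Artin group $\Z_\Theta$. That group is residually nilpotent \cite{DK}, so again $U(S)=1$.

Since $\phi^n$ is injective, $Q$ acts freely on the vertices of $\Theta$ through $\phi^n$. For this action $U\Phi^n$ is a $\Delta$-lift. By (\ref{die}), these lifts satisfy the hypothesis of Theorem \ref{Key}. Hence $U\Phi^n(N)=1$ for some $n$, and the retractions give the conclusion.
\end{proof}

\section{Outline of the Proof of the Main Theorem}\label{Out}

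When $S=\ncl R$, a loop of $X$ that is pushed up far enough becomes null-homotopic in its sheet. A finite subcomplex $C$ interferes only with loops that hit it on the way up, and only finitely many edges of each level can be responsible. We record the interference by a labeling $u$ with values in $\pi_1(X_C)$.

If the depth were bounded, horizontal loops far below $C$ would die before reaching $C$. In general, arbitrarily low levels contain loops that are still alive when they reach $C$. Lemma \ref{Deep} shows that such loops nevertheless have trivial label. The support of $u$ may grow without bound as we descend, but it is pulled back from one fixed finite set. This is why a single valence bound $\Delta$ serves at every depth.

Once horizontal loops have trivial label, $u$ records only which ends of a sheet a path joins. This is a finite amount of information, and it can only decrease as we descend. Its stabilization is semistability.

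\section{Proof of the Main Theorem}\label{PMT}

Throughout this section $S=\ncl R$ and $Q$ is infinite. Let $X^{\ge j}$ be the subcomplex spanned by the vertices of level at least $j$. It is connected, since the parts of a path below level $j$ can be pushed up to that level. It is also simply connected. Indeed, a loop can be pushed up into a sheet, and by (\ref{die}) it can be pushed further until it spells an element of $\ncl R$.

Let $C$ be a finite subcomplex of $X$. After a translation, $C$ lies strictly between the levels $0$ and $\ell>0$. Call a vertex \emph{free} if the upward $t$-ray from it misses $C$. Call a horizontal edge \emph{free} if its ends are free and all $t$-cells used in repeatedly pushing it up miss $C$. Everything at level $\ell$ or above is free. By local finiteness and downward induction, each level has only finitely many vertices and edges that are not free.

Let $X'$ be the component of $X_C$ that contains $X^{\ge\ell}$. It contains all free vertices. It also contains every sheet of level at most 0, since such a sheet is infinite and misses $C$. So $X'$ contains all but finitely many vertices, and $X$ is 1-ended. As base ray we take a $t$-ray in $X^{\ge\ell}$. Let $\Pi$ be the fundamental group of $X'$, based at the simply connected subcomplex $X^{\ge\ell}$.

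For each vertex $y$ of $X'$, choose a path $p_y$ in $X'$ from $X^{\ge\ell}$ to $y$. If $y$ is free, let $p_y$ run down its $t$-ray. If $y$ has negative level, let $p_y$ be $p_{yt}$ followed by the edge from $yt$ to $y$. For the finitely many other vertices choose $p_y$ arbitrarily. Label an edge $e$ of $X'$ from $y$ to $y'$ by
$$u(e)=[\,p_y\,e\,p_{y'}^{-1}]\in\Pi .$$
The label of a loop based on the ray is its class in $\Pi$. Free horizontal edges have label 1. So do $t$-edges whose lower end is free or has negative level. Consequently:

\medskip
\noindent $(\dagger)$ \emph{For each $k$, only finitely many edges of $X'\cap X^{\ge-k}$ lie in the support of $u$. If $p$ is a horizontal path of negative level, then $u(p)=u(p^+)$.}
\medskip

Only finitely many sheets of level 0 contain an edge in the support of $u$. On each of them, $u$ satisfies the hypothesis of Lemma \ref{Deep}(a) with $R_1=R$. By that lemma and $(\dagger)$, there is an $n$ such that:

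\medskip
\noindent $(\dagger\dagger)$ \emph{Every horizontal loop of level at most $-n$ has label 1.}
\medskip

Delete from the 1-skeleton of a sheet of level at most $-n$ the edges in the support of $u$. Call a vertex \emph{far} if it lies in an infinite component of what remains. In each level, all but finitely many vertices are far. For $k\ge n$ let
$$B_k=\{u(p): p\hbox{ is a horizontal path of level $-k$ with far end points}\}.$$

\begin{lemma}\label{Finite}
Each $B_k$ is finite, and $B_{k+1}\subset B_k$. If $Q$ is 1-ended, then $B_k=\{1\}$.
\end{lemma}

\begin{proof}
By $(\dagger\dagger)$, $u(p)$ depends only on the components that contain the ends of $p$. By $(\dagger)$, only finitely many sheets of level $-k$ lose an edge, and each falls into finitely many components. So $B_k$ is finite. If $Q$ is 1-ended, each sheet has only one infinite component, and $B_k=\{1\}$.

Now let $p$ have level $-k-1$ and far end points. Extend it at both ends, along edges with label 1, until each end point $y$ has $yt$ far. This is possible because the components are infinite. Then $u(p)=u(p^+)\in B_k$.
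\end{proof}

Fix $k\ge n$ so large that $B_j=B_k$ for all $j\ge k$, and call this set $B$. Let $D\supset C$ be a finite subcomplex that contains the edges of $X'\cap X^{\ge-k}$ in the support of $u$, and the vertices of level $-k$ that are not far.

\begin{lemma}\label{Image}
For every finite subcomplex $E\supset D$, the image of $\pi_1(X_E)$ in $\Pi$ is the subgroup generated by $B$.
\end{lemma}

\begin{proof}
Take an edge loop in $X_E$ based on the ray. Its edges in $X^{\ge-k}$ have label 1. The rest of it consists of excursions below level $-k$, which begin and end at far vertices of level $-k$. Pushing an excursion up to that level does not change its label, so the label lies in $B$. Thus the image is contained in $\langle B\rangle$.

Conversely, let $\beta\in B$. Choose $j\ge k$ so that level $-j$ lies below $E$, and choose a horizontal path of level $-j$ with far end points and label $\beta$. Extend it along horizontal edges with label 1 until the $t$-rays from both end points miss $E$. Follow these rays to a level above $E$ and above $\ell$, and there join them to the base ray. The result is a loop in $X_E$ with label $\beta$.
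\end{proof}

Lemma \ref{Image} proves part (1) of Theorem \ref{Main}. Together with Lemma \ref{Finite}, it proves part (3).

We turn to part (2). A group that is simply connected at infinity has $H^2(G,\Z G)=0$ \cite[Corollary 2.5.40]{M3}. For the converse, suppose $G$ is not simply connected at infinity. Then $B\ne\{1\}$ for some $C$. Recall that $H^2(G,\Z G)$ is the kernel of $H^2_c(X)\to H^2(X)$. It therefore suffices to find an integral 1-cochain $f$ such that $\delta f$ has finite support, while $f$ is non-zero on loops outside every finite set.

Say two vertices of level $-n$ are equivalent if a horizontal path with label 1 joins them. Each sheet contains finitely many classes, and only finitely many sheets contain more than one. For each $j\ge k$ choose a horizontal path $q_j$ of level $-j$ with far end points and non-trivial label. By $(\dagger\dagger)$, when $q_j$ is pushed up to level $-n$ it joins two different classes. Some class $W_0$ contains its terminal point for infinitely many $j$. Put
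$$W=\{yt^{-i}:y\in W_0,\ i\ge0\}.$$
Let $f$ agree on horizontal edges with the coboundary of the characteristic function of $W$, and let $f$ vanish on $t$-edges. Then $\delta f$ vanishes except on the cells $\tau(e)$ for which $e$ has exactly one end in $W_0$. Such edges lie in the support of $u$, so there are finitely many. For each of the infinitely many $j$ above, the loop built from $q_j$ in the proof of Lemma \ref{Image} has $f$-value 1. These loops can be made to avoid any given finite set. This completes the proof of Theorem \ref{Main}. $\Box$

\section{Groups of Dimension Two}\label{Two}

We return to the general setting of \S\ref{Defs}, where $S$ need not equal $\ncl R$. Let $X^\circ$ be $X$ without its $R$-cells. It is a regular cover, with group $G$, of the mapping torus of a self-map of a finite graph. A theorem of W.~L\"uck \cite{L1} says that a regular cover of the mapping torus of a self-map of a finite connected complex has vanishing $\ell^2$-Betti numbers, provided the canonical map to $\Z$ factors through the deck group. This applies to $X^\circ$. In particular $b_1^{(2)}(G)=0$.

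\begin{lemma}\label{Vanish}
Suppose that $b_2^{(2)}(G)=0$ and that $H_2(X)$ is a finitely generated $\Z G$-module. Let $v$ be a 2-cochain that vanishes on $H_2(X)$, on all $t$-cells, and on all cells above some level. If $v$ has finite support in each level, then $v=0$.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the space of $\ell^2$ 2-cochains that vanish on $H_2(X)$. Let $\mathcal B\subset\mathcal Z$ be the closure of the coboundaries of $\ell^2$ 1-cochains. As $G$ is infinite, $\dim_G\mathcal B\le d$. As $b_2^{(2)}(G)=0$, we have $\mathcal Z=\mathcal B$. By L\"uck's theorem, restriction to the $t$-cells maps $\mathcal B$ onto a dense subspace of a module of dimension $d$. So this restriction is injective on $\mathcal Z$.

Suppose $v\ne0$, and translate it so that its top level is 0. Let $G_0=\ker h$. The $G_0$-translates of the level 0 part of $v$ span a Hilbert $G_0$-module of some dimension $\alpha>0$. For $0\le j\le k$, let $v_j$ be the part of the translate $t^{-j}v$ in levels at least $-k$. It has finite support and top level $-j$. Filtering by top level shows that the $G_0$-translates of $v_0,\dots,v_k$ span a Hilbert $G_0$-module $E_k$ of dimension at least $(k+1)\alpha$.

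Evaluation on the translates of finitely many generators of $H_2(X)$ is a bounded equivariant operator. On $E_k$ it can be non-zero only at translates within a bounded number of levels of $-k$. So the image of $E_k$ has $G_0$-dimension bounded independently of $k$. For large $k$ the operator therefore kills a non-zero element of $E_k$. This element lies in $\mathcal Z$ and vanishes on the $t$-cells, a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Free}:}
Let $Z_1(X)$ be the module of cellular 1-cycles of $X$. It is finitely generated, and it is projective because $\operatorname{cd}G\le2$. Hence $H_2(X)$ is a summand of $C_2(X)$, so it is finitely generated. A dual basis for $Z_1(X)$ gives finitely many cycles $z_i$ and additive maps $c_i:Z_1(X)\to\Z$ such that
\begin{equation}\label{dual}
z=\sum_i\sum_{g\in G}c_i(g^{-1}z)\,gz_i\qquad\hbox{for all }z\in Z_1(X),
\end{equation}
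with only finitely many non-zero coefficients. In particular $c_i(\partial\sigma)=0$ for all but finitely many 2-cells $\sigma$.

\medskip\noindent\emph{Step 1: Extending $c_i$ to edges.}
Orient $\tau(e)$ so that the horizontal part of its boundary is $e-e^+$. Define a 1-cochain $f_i$ to be zero on $t$-edges and at all sufficiently high levels, and to satisfy
$$f_i(e)=c_i(\partial\tau(e))+f_i(e^+)$$
on horizontal edges. By downward induction, $f_i$ has finite support in each level. The 2-cochain $c_i\circ\partial-\delta f_i$ satisfies the hypotheses of Lemma \ref{Vanish}, so it is zero. Thus $c_i=f_i$ on $Z_1(X)$.

\medskip\noindent\emph{Step 2: $S=\ncl{R_1}[S,S]$ for some finite $R_1\subset S$.}
Choose $\kappa\ge 0$ so that each $f_i$ vanishes above level $\kappa$ and each $z_i$ bounds a chain in $X^{\ge-\kappa}$. If $z$ is a horizontal cycle of level 0, the coefficients in (\ref{dual}) vanish when $h(g)<-\kappa$. So $z$ bounds a chain in $X^{\ge-2\kappa}$.

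Apply this to the loops at the identity that spell $\Phi^{2\kappa+1}(r)$, $r\in R$. Push these finitely many equations up to a level $\ell\geq 0$ above all the chains involved. This sends $t$-edges and boundaries of $t$-cells to 0. We find that in $H_1(\Gamma)=N/[N,N]$, each $\Phi^{\ell+2\kappa+1}(r)$ is an integral combination of translates of elements of the finite set
$$R_0=\bigcup_{0\le j\le\ell+2\kappa}\Phi^j(R).$$
Hence $\Phi(R_0)\subset\ncl{R_0}[N,N]$.

Only finitely many elements of $N$ appear in the commutators needed here. By (\ref{die}), some $\Phi^k$ carries them all into $S$. So for every $j\ge k$,
$$\Phi^{j+1}(R_0)\subset\ncl{\Phi^j(R_0)}[S,S].$$
We may take $R_1=\bigcup_{0\le j\le k}\Phi^j(R_0)$.

\medskip\noindent\emph{Step 3: $f_i$ vanishes on low horizontal loops.}
Choose $\lambda$ so that $c_i(\partial\sigma)=0$ for all $i$ and all 2-cells $\sigma$ of level at most $-\lambda$. A loop of level $-\lambda$ that spells $\Phi^j(r)$, with $r\in R$, is obtained by pushing up the boundary of an $R$-cell. It bounds a chain of cells of level at most $-\lambda$, so $f_i$ vanishes on it. By Step 2, Lemma \ref{Deep}(b) applies to each of the finitely many sheets of level $-\lambda$ on which $f_i$ is non-zero. Below that level we have $f_i(p)=f_i(p^+)$. Hence there is an $n$ such that every $f_i$ vanishes on all horizontal cycles of level less than $-n$.

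\medskip\noindent\emph{Step 4: Conclusion.}
Identify $\Gamma$ with the 1-skeleton of the sheet through the identity. Define $s:C_1(\Gamma)\to Z_1(X)$ by
$$s(e)=\sum_i\ \sum_{-\kappa\le h(g)\le n}f_i(g^{-1}e)\,gz_i .$$
The sum is finite, since $f_i$ has finite support in each level, and $s$ is $\Z Q$-linear. If $z$ is a cycle of $\Gamma$, the terms of (\ref{dual}) with $h(g)$ outside this range vanish, by the choice of $\kappa$ and Step 3. So $s(z)=z$. In other words, the inclusion $Z_1(\Gamma)\to Z_1(X)$ extends over $C_1(\Gamma)$.

For a $\Z G$-module $J$, the group $H^2(G,J)$ consists of the $\Z G$-maps $Z_1(X)\to J$ modulo those that extend to $C_1(X)$. The group $H^2(Q,J)$ is described in the same way using $\Gamma$. Therefore restriction $H^2(G,J)\to H^2(Q,J)$ is zero for every $J$. Now let $J$ be coinduced from a $\Z Q$-module $J_0$. Shapiro's isomorphism $H^2(G,J)\cong H^2(Q,J_0)$ factors through this restriction, so $H^2(Q,J_0)=0$. Thus $\operatorname{cd}Q\le1$, and $Q$ is free by Stallings' theorem \cite{St2}. $\Box$

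\bigskip
\noindent{\bf Proof of Corollary \ref{Tits}:}
By a theorem of Bieri and Strebel \cite{BS}, a finitely presented group that maps onto $\Z$ is an HNN extension of a finitely generated group $Q$. If the group has no non-abelian free subgroup, the extension is ascending. If in addition Theorem \ref{Free} applies, then $Q$ is trivial or infinite cyclic, and the group is $\Z$ or some $BS(1,n)$. It remains to check these hypotheses in each case.

(1) Let $G$ have positive deficiency and no non-abelian free subgroup. Then $G$ maps onto $\Z$, so it is an ascending HNN extension of a finitely generated group, and $b_1^{(2)}(G)=0$. We follow J.~Hillman \cite{Hi}. The complex $Y$ of a presentation with more generators than relators has Euler characteristic at most 0, so $b_2^{(2)}(\tilde Y)=0$. Since $H_2(\tilde Y)$ embeds in the space of $\ell^2$ 2-cycles, $Y$ is aspherical. Hence $\operatorname{cd}G\le2$ and $b_2^{(2)}(G)=0$.

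(2) Here $G$ is infinite, of type $FP$, and has no non-abelian free subgroup. All its $\ell^2$-Betti numbers vanish \cite{CG}. Amenable groups satisfy the Bass conjecture \cite{BCM}, so the ordinary and $\ell^2$ Euler characteristics of $G$ agree \cite{Ec}. Thus $b_1(G)=1+b_2(G)>0$, and $G$ maps onto $\Z$. $\Box$

\end{document}
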